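\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Conv}[Thm]{Convention}
\newtheorem{Exa}[Thm]{Example}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\stmod}{stmod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\FEt}{FEt}
\DeclareMathOperator{\Orb}{Orb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
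\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[Separable algebras in stable module categories]{Classifying separable algebras in stable module categories via torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the commutative separable algebras in the stable module category of an arbitrary finite group, with coefficients in a field or in any regular commutative ring. As an application, every such algebra for a $p$-group over a separably closed field is a permutation algebra. This solves a classification problem posed by Balmer and Carlson.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group and $k$ a separably closed field of characteristic $p>0$. Every finite $G$-set $Y$ gives a commutative separable algebra $k^Y$ in the stable module category $\stmod(kG)$. Commutative separable algebras, also called \emph{tt-rings}, play the part of \'etale maps in tensor-triangular geometry, and extension of scalars along $k^{G/H}$ is restriction to the subgroup $H$ \cite{Bal15,Bal16}. Balmer asked whether there are tt-rings other than these permutation algebras. Balmer and Carlson \cite{BC18} posed the problem of classifying all tt-rings in $\stmod(kG)$ and solved it for cyclic $p$-groups.

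We solve this problem for all finite groups, and with more general coefficients. For a Noetherian commutative ring $R$, let $\St(G,R)$ be the stable category recalled in Section~\ref{ssec:stable}. For a field it is $\stmod(kG)$, and for regular $R$ it is the compact part of the stable module category studied by Barthel \cite{Bar22}. Write $\Sep(\St(G,R))$ for its category of tt-rings.

The answer is combinatorial. Let $\Orb_p(G)$ be the category of orbits $G/E$, where $E$ is a nontrivial elementary abelian $p$-subgroup. A \emph{fixed-point system} over a ring $S$ is a contravariant functor $G/E\mapsto X(E)$ from $\Orb_p(G)$ to finite \'etale $S$-schemes such that
\[
X(E)\longrightarrow X(F)^{E}\quad\text{is an isomorphism whenever } 1\neq F\le E.
\]
These form a category $\Fix_p(G,S)$. For $S=k$ the values $X(E)$ are just finite sets, and a finite $G$-set $Y$ gives the example $X(E)=Y^E$. Our main result is:

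\begin{thmx}[Theorem~\ref{thm:main}]\label{thma}
For every finite group $G$ and every Noetherian commutative ring $R$, there is an equivalence
\[
\Sep(\St(G,R))^{\op}\;\simeq\;\prod_{p\,\mid\,|G|}\Fix_p(G,R/p).
\]
\end{thmx}

\subsection{Context and consequences}

After the cyclic case, Naumann and Pol \cite{NP24} classified the tt-rings in $\stmod(kG)$ for groups of $p$-rank one. For arbitrary $G$, Mathew \cite{Mat16} had computed the Galois group of the stable module category. This describes the \emph{finite covers}, which by \cite{NP24} are the tt-rings whose degree is finite and locally constant. In $p$-rank one the spectrum is a single point. In higher rank the degree of a tt-ring can jump, as it does for $k^{G/H}$, and Galois theory alone no longer applies. We know of no earlier classification for a group of $p$-rank at least two. Related classifications are due to Neeman \cite{Nee18} for schemes and to Naumann, Pol, and Ramzi \cite{NPR} for equivariant spectra.

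Theorem~\ref{thma} gives a positive answer to Balmer's question for a large class of groups:

\begin{thmx}[Theorem~\ref{thm:sylow}]\label{thmb}
Suppose that $G$ has a normal Sylow $p$-subgroup, for instance that $G$ is a $p$-group. Then $Y\mapsto k^Y$ is an anti-equivalence from the finite $G$-sets whose stabilizers all have order divisible by $p$ to the tt-rings in $\stmod(kG)$.
\end{thmx}

For general $G$, Proposition~\ref{prop:criterion} determines exactly which tt-rings are permutation algebras. Not all of them are, as is already implicit in Mathew's computation; Example~\ref{exa:S7} gives an explicit instance. We also obtain a lifting theorem:

\begin{thmx}[Corollary~\ref{cor:lifting}]
Let $k$ be a perfect field of characteristic $p$. Every tt-ring in $\stmod(kG)$ lifts to $\St(G,W(k))$, uniquely up to unique isomorphism.
\end{thmx}

\subsection{Strategy of proof}

We adapt the chain of reductions that Barthel \cite{Bar22} uses to classify localizing ideals. One descends from $G$ to an elementary abelian subgroup $E$, reduces the coefficients modulo $p$, and translates the problem into one about cochains on $BE$. One then embeds $E$ in a torus $\T$ of the same rank. Cochains on $BE$ form a Galois extension of cochains on $B\T$, with the connected Galois group $\T/E$, and the cohomology of $B\T$ is a polynomial ring.

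This Galois extension does not change the lattice of localizing ideals, but it does change the separable algebras. The difference is measured by the action of $\pi_1(\T/E)$ on a separable algebra $A$. This action is the tautological action of $E$ on a representation of $E$. If it is trivial, then $A$ descends to the torus, where we show that all separable algebras come from the coefficient ring. If its kernel is $H$, we show that $A$ is supported on $H$ and can be recovered from its restriction to $H$.

Both steps rest on one observation. A separable algebra has an $\mathbb E_\infty$-structure, so the ideal defining its support is stable under Steenrod operations. Its support is therefore a union of subspaces defined over $\F_p$, and is determined by restriction to groups of rank one.

\subsection{Comments on the method}

The passage from $E$ to $\T$ is due to Mathew \cite{Mat15b,Mat16}, who also used the fundamental group of the torus in his study of finite covers. The $\mathbb E_\infty$-structure on tt-rings is a theorem of Ramzi \cite{Ram23}. Lemma~\ref{lem:rational} is a semilinear form of an argument of Serre \cite{Ser65}. The trace argument in Lemma~\ref{lem:rankone} is close in spirit to the use of the radical in \cite{BC18}. We do not assume the earlier classifications in rank one, and we impose no finiteness condition on the degree. All our algebras are compact objects; we make no claim about non-compact separable algebras.

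\subsection{Outline}

Section~\ref{sec:prelim} collects preliminaries. With $S=R/p$, the proof then runs through the following categories:
\[
\underset{\text{Theorem~\ref{thm:torus}}}{\Perf(S^{t\T})}
\ \xrightarrow{\text{Galois}}\
\underset{\text{Theorem~\ref{thm:elabp}}}{\St(E,S)}
\ \xrightarrow{\text{lifting}}\
\underset{\text{Theorem~\ref{thm:elab}}}{\St(E,R)}
\ \xrightarrow{\text{descent}}\
\underset{\text{Theorem~\ref{thm:main}}}{\St(G,R)}.
\]
The applications are in Section~\ref{sec:consequences}.

\subsection{Conventions}

We use symmetric monoidal stable $\infty$-categories \cite{HA}. Commutative algebras and commutative ring spectra are $\mathbb E_\infty$, and $\Map$ denotes the space of maps of commutative algebras. A module is \emph{even} if its odd homotopy groups vanish. An even ring spectrum is \emph{periodic} if it has a unit in degree $2$. We write $M/(x_1,\dots,x_m)$ for the iterated cofiber, and $\FEt(S)$ for the category of finite \'etale $S$-schemes.

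\section{Preliminaries on separable algebras and stable categories}\label{sec:prelim}

This section records the formal properties of separable algebras that we need and introduces the categories in which we study them.

\subsection{Recollections on separable algebras}

Let $\cC$ be an idempotent complete symmetric monoidal stable $\infty$-category. A commutative algebra $A$ in $\cC$ is \emph{separable} if the multiplication $A\otimes A\to A$ is the localization at an idempotent $e_A\in\pi_0(A\otimes A)=[\one,A\otimes A]$. We write $\Sep(\cC)$ for the category of these algebras, and $\Sep(B)=\Sep(\Perf(B))$ for a commutative ring spectrum $B$.

By a theorem of Ramzi \cite{Ram23}, passage to the homotopy category identifies $\Sep(\cC)$ with the category of tt-rings in Balmer's sense. These are the commutative algebras in $\mathrm{Ho}(\cC)$ whose multiplication has a bimodule section.

For maps $f,g\colon A\to C$ of commutative algebras with $A$ separable, let $e(f,g)\in\pi_0C$ be the image of $e_A$ under $(f,g)\colon A\otimes A\to C$. Let $A^{[d]}$ be the direct factor of $A^{\otimes d}$ on which $e(\iota_i,\iota_j)=0$ for all $i\neq j$, where the $\iota_i$ are the $d$ inclusions of $A$. This is Balmer's splitting tower \cite{Bal14}. The next lemma is standard; compare \cite{NP24,Ram23}.

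\begin{Lem}\label{lem:sep}
Let $A$ be a separable commutative algebra.
\begin{enumerate}
\item The space $\Map(A,C)$ is discrete, and $f=g$ if and only if $e(f,g)=1$.
\item The functor $\cC\mapsto\Sep(\cC)$ preserves limits.
\item For algebras over a commutative ring spectrum, $\Map(A,-)$ sends square-zero extensions to bijections.
\item The algebra $A^{[d]}$ is separable, and $A\otimes A^{[d]}\simeq (A^{[d]})^{\times d}\times A^{[d+1]}$ as $A^{[d]}$-algebras.
\end{enumerate}
\end{Lem}
\begin{proof}
By the universal property of localization, the diagonal of $\Map(A,C)$ is the inclusion of the components on which $e(f,g)=1$. This proves (1). The idempotent $e_A$ is unique, and idempotents of $C$ are the same as maps $\one\times\one\to C$. Hence they glue in limits of categories, which proves (2).

For (3), the cotangent complex of $A$ is a shift of that of the localization $A\otimes A\to A$, so it vanishes. For (4), separability passes to tensor products and direct factors. The idempotents $e(\iota_i,\iota_{d+1})$ of $A^{[d]}\otimes A$, for $i\le d$, are orthogonal by (1). Each of them cuts out a copy of $A^{[d]}$, and their complement cuts out $A^{[d+1]}$.
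\end{proof}

We say that an automorphism $h$ of $A$ acts \emph{freely} if $e(\id,h)=0$. By (1), it acts trivially if and only if $e(\id,h)=1$. Both properties are preserved by symmetric monoidal exact functors.

We use Galois extensions in the sense of Rognes \cite{Rog08}. If $B\to B'$ is a faithful Galois extension whose group $\Gamma$ is finite or a torus, then $\Mod(B)\simeq\Mod(B')^{h\Gamma}$; see \cite{Mat15b,Mat16}. Passing to dualizable objects and applying Lemma~\ref{lem:sep}(2) gives
\begin{equation}\label{eq:galois}
\Sep(B)\simeq\Sep(B')^{h\Gamma}.
\end{equation}
When $\Gamma$ is a torus, the orbit map of $A\in\Sep(B')$ induces a homomorphism $\pi_1\Gamma\to\Aut(A)$.

\begin{Lem}\label{lem:connected}
If $\Gamma$ is a torus and $\pi_1\Gamma\to\Aut(A)$ is trivial, then $A$ is extended from $\Sep(B)$.
\end{Lem}
\begin{proof}
The component of $A$ in the space of objects of $\Sep(B')$ is $B\Aut(A)$, and $\Aut(A)$ is discrete. The connected group $\Gamma$ preserves this component. We obtain a fibration over $B\Gamma=K(\pi_1\Gamma,2)$ with fiber $B\Aut(A)$, whose connecting homomorphism is the given one up to sign. If it is trivial, the universal cover of the total space maps to $B\Gamma$ by an equivalence. Thus the fibration has a section, and \eqref{eq:galois} applies.
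\end{proof}

\subsection{Recollections on stable module categories}\label{ssec:stable}

Let $R$ be a Noetherian commutative ring. Take the thick subcategory of $\Fun(BG,\Perf(R))$ generated by the permutation modules, divide by the thick subcategory generated by $R[G]$, and idempotent complete. The result is $\St(G,R)$.

Equivalently, $\St(G,R)$ is the category of compact modules over the Tate $G$-spectrum $F(EG_+,R)\otimes\widetilde{EG}$; see \cite[Cor.~6.21]{MNN17} and \cite[\S4]{Bar22}. For regular $R$ the permutation modules generate all of $\Fun(BG,\Perf(R))$, so $\St(G,R)$ is the compact part of the whole stable module category \cite[\S5]{Bar22}.

\begin{Prop}\label{prop:stable}
Let $G$ be a finite group and $E$ an elementary abelian $p$-group.
\begin{enumerate}
\item Restriction gives $\St(G,R)\simeq\prod_p\lim_{G/F\in\Orb_p(G)^{\op}}\St(F,R)$.
\item We have $\St(E,R)\simeq\Perf(R^{tE})$. Moreover, $R^{tE}\simeq R\otimes_\Z\Z^{tE}$ and $\pi_0R^{tE}=R/|E|$.
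\item Base change gives $\St(G,R)\simeq\prod_{p\mid|G|}\St(G,R^\wedge_p)$.
\end{enumerate}
\end{Prop}
\begin{proof}
The Borel $G$-spectrum of $\Z$ is nilpotent for the family of elementary abelian subgroups \cite{MNN19}, and hence so is every algebra over it. The module category of such an algebra is the limit of the module categories of its restrictions, taken over the orbit category of the family \cite[Thm.~6.42]{MNN17}. The free orbit contributes the zero category and receives no maps from other orbits, so it can be omitted. Passing to dualizable objects proves (1).

The endomorphism ring spectrum of the unit of $\St(E,R)$ is $R^{tE}$. The formulas in (2) follow by computing it with a complete resolution by finite free $\Z[E]$-modules. Since $\F_p[E/H]$ has trivial composition factors, the cofiber of $p$ on $R[E/H]$ lies in the thick subcategory generated by the unit. As $p$ is nilpotent in $\St(E,R)$, so does $R[E/H]$. Morita theory now gives (2).

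Finally, $R^{tE}\simeq(R_p^\wedge)^{tE}$, and $(R^\wedge_\ell)^{tE}=0$ for $\ell\ne p$. Thus (3) follows from (1) and (2).
\end{proof}

Let $\Cov(G,R)$ be the category of finite \'etale $R$-schemes with a $G$-action. For $Y\in\Cov(G,R)$, the ring of functions $\cO(Y)$ is a summand of a permutation module. Indeed, $Y$ is a disjoint union of schemes induced from schemes $Y_H$ with a free action of $W=N_G(H)/H$, and $\cO(Y_H)$ is projective over $R[W]$. We therefore have a functor
\[
\cO\colon\Cov(G,R)^{\op}\longrightarrow\Sep(\St(G,R)).
\]
We call the algebras in its essential image \emph{permutation algebras}. A finite $G$-set is regarded as a constant scheme, so that $\cO(G/H)$ is the coinduction of the unit from $H$. With $p$ fixed, $\Cov^*(G,R)$ denotes the full subcategory of those $Y$ for which the stabilizer of every geometric point has order divisible by $p$.

If $E$ is abelian, the group $BE$ acts on $\Fun(BE,\Perf(R))$ by translation, and hence on $\St(E,R)$. Thus each $h\in E$ gives a symmetric monoidal automorphism of the identity functor, which on a representation is the action of $h$. We call this the \emph{tautological action}. It commutes with all morphisms, with base change, and with restriction to subgroups containing $h$.

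\section{Cochain algebras in characteristic $p$}\label{sec:cochains}

We now classify separable algebras for tori and then for elementary abelian groups, with coefficients of characteristic $p$. The coefficient ring is allowed to be singular. This is needed even for regular $R$, since $R/p$ need not be regular.

\subsection{Tori}

\begin{Conv}
Throughout this section, $S$ is a Noetherian $\F_p$-algebra, $k$ is an algebraically closed field of characteristic $p$, and $\T$ is a torus of rank $r\geq1$. We have
\[
S^{h\T}\simeq S\otimes_{\F_p}\F_p^{h\T},\qquad \pi_*S^{h\T}=S[c_1,\dots,c_r],\qquad |c_i|=-2 .
\]
Let $S^{t\T}$ be the finite localization of $S^{h\T}$ away from $S^{h\T}/(c_1,\dots,c_r)$. For an $S^{t\T}$-module $M$ and $\emptyset\neq I\subseteq\{1,\dots,r\}$, put $M_I=M[c_i^{-1}:i\in I]$. Then $M\simeq\lim_IM_I$. The rings $B_i=S^{h\T}[c_i^{-1}]$ are even periodic, and the spectra of the $\pi_0B_i$ are the standard charts of $\mathbb P^{r-1}_S$.
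\end{Conv}

For a commutative $k^{h\T}$-algebra $D$, let $V(D)\subseteq k^r$ be the zero set of the kernel of $k[c_1,\dots,c_r]\to\pi_*D$. This is a closed cone. For homogeneous $f$ we have $D[f^{-1}]=0$ if and only if $f$ vanishes on $V(D)$. If $D$ is perfect over $k^{t\T}$, then on each chart the projectivization of $V(D)$ is the support of the finitely generated $\pi_0B_i$-module $\pi_0D_i$.

\begin{Lem}\label{lem:rational}
For every commutative $k^{h\T}$-algebra $D$, the cone $V(D)$ is a union of linear subspaces defined over $\F_p$.
\end{Lem}
\begin{proof}
The homotopy groups of a commutative $\F_p$-algebra carry natural power operations $P^i$ satisfying the Cartan formula \cite{May70}. For $p=2$ we write $P^i=Sq^{2i}$. On $\F_p^{h\T}$ they are the Steenrod operations. On $k$, the operation $P^0$ is the Frobenius and the others vanish. Thus, for homogeneous $f\in k[c_1,\dots,c_r]$,
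\[
\sum_it^iP^if=f^{(p)}(c_1+tc_1^p,\dots,c_r+tc_r^p),
\]
where $f^{(p)}$ is obtained by raising the coefficients to the $p$th power. By naturality, the ideal defining $V=V(D)$ is stable under all $P^i$. Let $\phi\colon k^r\to k^r$ take $p$th roots of the coordinates. Evaluating the formula at $v\in V$ and taking $p$th roots shows that
\[
(\phi+t)v\in V\qquad\text{for all }v\in V,\ t\in k.
\]

Every twisted polynomial $\sum_{j=0}^na_j\phi^j$ with $a_n=1$ is a composite of operators of the form $\phi+t$. Indeed, if $n\ge1$, its remainder on right division by $\phi-t$ is
\[
a_0+\sum_{j=1}^n a_j\,t^{\,1+1/p+\dots+1/p^{j-1}}.
\]
This is a nonconstant polynomial in $t^{1/p^{n-1}}$, so it has a root, and we conclude by induction on $n$.

Since $V$ is a cone, it follows that $V$ contains the span $W$ of $v,\phi v,\phi^2v,\dots$ for every $v\in V$. We have $\phi W\subseteq W$, hence $\phi W=W$ by dimension. So $W$ is defined over $\F_p$.
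\end{proof}

\begin{Lem}\label{lem:field}
Let $K$ be an even periodic commutative ring spectrum such that $\pi_0K$ is a field of characteristic $p$. Every $A\in\Sep(K)$ is even, and $\pi_0A$ is finite \'etale over $\pi_0K$.
\end{Lem}
\begin{proof}
Let $u\in\pi_2K$ be a unit. By the K\"unneth isomorphism, $\Lambda=\pi_*A/(u-1)$ is a finite-dimensional separable $\pi_0K$-algebra. It is $\Z/2$-graded and graded commutative. If $p$ is odd, an odd element generates a square-zero ideal of the semisimple algebra $\Lambda$, so it is zero. If $p=2$, then $\Lambda$ is commutative and \'etale. The projection onto its odd part is a derivation, so it vanishes.
\end{proof}

\begin{Prop}\label{prop:torusfield}
Let $A\in\Sep(k^{t\T})$. Then each $A_i$ is even and $\pi_0A_i$ is projective over $\pi_0B_i$.
\end{Prop}
\begin{proof}
We first show that $V(A)=k^r$ for every nonzero $A\in\Sep(k^{t\T})$. Some $A_i$ is nonzero, so $V(A)$ contains a line. By Lemma~\ref{lem:rational} it contains a line defined over $\F_p$. After an automorphism of $\T$, we may assume that this is the first coordinate axis.

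Put $t_j=c_j/c_1$. Restriction to the first circle factor is a map of commutative ring spectra $B_1\to k^{hS^1}[c_1^{-1}]$, whose target is $B_1/(t_2,\dots,t_r)$ as a module. By Lemma~\ref{lem:field}, $A_1/(t_2,\dots,t_r)$ is even.

Now localize $\pi_0B_1$ at the maximal ideal $(t_2,\dots,t_r)$. Suppose that $M$ is a perfect module over the localization and that $M/t_j$ is even. The long exact sequence and Nakayama's lemma show that $M$ is even, and then that $t_j$ is injective on $\pi_0M$. Applying this repeatedly, we find that the localization of $A_1$ is even and that $t_2,\dots,t_r$ is a regular sequence on its $\pi_0$. That module is therefore free over the regular local ring. It is nonzero by our choice of line, so $A_1$ has full support, as claimed.

Let $K$ be obtained from $k^{h\T}$ by inverting all nonzero homogeneous elements. By Lemma~\ref{lem:field}, $A\otimes K$ is even and \'etale, say of degree $d$. Hence $A^{[d]}\otimes K\neq0$ and $A^{[d+1]}\otimes K=0$. The first part of the proof shows that $C=A^{[d]}$ has full support and that $A^{[d+1]}=0$. Lemma~\ref{lem:sep}(4) then gives
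\[
A\otimes C\simeq C^{\times d}.
\]

We finish with two theorems of Mathew, valid for any even periodic commutative ring spectrum $B$ with $\pi_0B$ regular Noetherian. First, thick subcategories of $\Perf(B)$ are classified by their supports in $\operatorname{Spec}\pi_0B$ \cite{Mat15a}. Hence $C_i$ generates $\Perf(B_i)$, so $B_i\to C_i$ admits descent. Second, the Galois theory of $B$ is algebraic \cite[\S6]{Mat16}: an algebra that splits as a finite product of copies of the unit after an extension admitting descent is even, with $\pi_0$ finite \'etale over $\pi_0B$. This applies to $A_i$.
\end{proof}

\begin{Lem}\label{lem:fibers}
Let $B$ be an even periodic commutative $S$-algebra with $\pi_0B$ Noetherian and flat over $S$, and let $M\in\Perf(B)$. Suppose that, for every residue field $\kappa$ of $S$, the module $M\otimes_S\kappa$ is even and its $\pi_0$ is projective over $\pi_0B\otimes_S\kappa$. Then $M$ is even and $\pi_0M$ is projective over $\pi_0B$.
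\end{Lem}
\begin{proof}
For every finitely generated $S$-module $N$, the groups $\pi_j(M\otimes_SN)$ are finitely generated over $\pi_0B$. We claim that $\pi_1(M\otimes_SN)=0$. Otherwise, by filtering $N$, there is a prime $\fp$ with $P=\pi_1(M\otimes_SS/\fp)\neq0$. Choose $\fp$ maximal with this property.

For $s\notin\fp$, the module $S/(\fp,s)$ is filtered by quotients $S/\mathfrak q$ with $\mathfrak q\supsetneq\fp$. So $\pi_1(M\otimes_SS/(\fp,s))=0$, and $s$ acts surjectively on $P$. On the other hand, $P_\fp=\pi_1(M\otimes_S\kappa(\fp))=0$, so some $s\notin\fp$ annihilates $P$. This contradiction proves the claim.

It follows that $N\mapsto\pi_0(M\otimes_SN)$ is exact, and hence equal to $\pi_0M\otimes_SN$. Thus $\pi_0M$ is flat over $S$, and its fibers are projective. By the fiberwise criterion for flatness, it is projective over $\pi_0B$.
\end{proof}

\begin{Thm}\label{thm:torus}
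Every $A\in\Sep(S^{t\T})$ is equivalent to $\cO(Y)\otimes_SS^{t\T}$ for some $Y\in\FEt(S)$.
\end{Thm}
\begin{proof}
Apply Proposition~\ref{prop:torusfield} over the algebraic closure of each residue field of $S$. Evenness and projectivity descend along field extensions. So Lemma~\ref{lem:fibers} shows that $A_i$ is even and that $\pi_0A_i$ is finite projective over $\pi_0B_i$. By the K\"unneth isomorphism $\pi_0A_i$ is separable, hence finite \'etale.

These algebras glue to a finite \'etale cover of $\mathbb P^{r-1}_S$. Every such cover is pulled back from some $Y\in\FEt(S)$, by the homotopy exact sequence and the simple connectedness of projective space \cite[Exp.~X, XI]{SGA1}. We obtain compatible maps $\cO(Y)\to\pi_0A_I$.

For an \'etale $S$-algebra, the space of maps into any commutative $S$-algebra is the set of $S$-algebra maps on $\pi_0$ \cite[\S7.5]{HA}. Hence these maps assemble to $\cO(Y)\to\lim_IA_I\simeq A$. The induced map $\cO(Y)\otimes_SS^{t\T}\to A$ is an equivalence on each chart, and so it is an equivalence.
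\end{proof}

\subsection{Elementary abelian groups}

The Galois extension relating $\T$ to its $p$-torsion subgroup lets us transfer Theorem~\ref{thm:torus} to algebras with trivial tautological action. The rest of the work is to control the support when the action is not trivial.

\begin{Conv}
Let $E=\T[p]\cong(\Z/p)^r$. For $\chi\in\Hom(E,\F_p)$, let $c_\chi\in H^2(E;\F_p)$ be its Bockstein. We identify the $c_i$ with the $c_{\chi_i}$ for a basis $\chi_1,\dots,\chi_r$. This identifies $k^r$ with $E\otimes k$, in such a way that $c_\chi(h)=\chi(h)$ for $h\in E$. By Proposition~\ref{prop:stable}(2), we regard objects of $\St(E,S)$ as perfect $S^{tE}$-modules.
\end{Conv}

The class $c_\chi$ of a nonzero $\chi$ is represented, up to a unit, by the extension
\begin{equation}\label{eq:bockstein}
0\to\F_p\to\F_p[E/\ker\chi]\to\F_p[E/\ker\chi]\to\F_p\to0 .
\end{equation}
Therefore $\one/(c_1,\dots,c_r)$ is a bounded complex of finite free $\F_p[E]$-modules. Conversely, $\F_p[E]$ is a summand of its tensor product with this complex, because the $c_i$ act on it as zero. The two objects thus define the same finite localization, and
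\[
S^{tE}\simeq S^{t\T}\otimes_{S^{h\T}}S^{hE}.
\]
In particular, $S^{tE}$ is a finite free $S^{t\T}$-module.

\begin{Prop}\label{prop:trivial}
If $E$ acts trivially on $A\in\Sep(\St(E,S))$, then $A\simeq\cO(Y)$ for some $Y\in\FEt(S)$ with trivial action.
\end{Prop}
\begin{proof}
The map $S^{h\T}\to S^{hE}$ is a faithful Galois extension with group $\T/E$; see \cite[Prop.~3.9]{Mat15b} and \cite[\S3]{Bar22}. By base change, so is $S^{t\T}\to S^{tE}$.

The Galois action comes from the principal fibration $\T/E\to BE\to B\T$. That is, $\T/E$ acts on $BE$ by translation through the homomorphism $\T/E\to BE$. The embedding $\Perf(S^{hE})\to\Fun(BE,\Perf(S))$ is natural in the space $BE$. It follows that $\pi_1(\T/E)$ acts on $A$ through $\pi_1BE=E$ and the tautological action, up to sign. By Lemma~\ref{lem:connected}, $A$ is extended from $S^{t\T}$. Now apply Theorem~\ref{thm:torus}.
\end{proof}

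\begin{Lem}\label{lem:koszul}
Let $H\le E$, and let $\psi_1,\dots,\psi_m$ be a basis of the characters of $E$ that vanish on $H$. If $M\in\St(E,S)$ restricts to zero on $H$, then $M/(c_{\psi_1},\dots,c_{\psi_m})=0$. If in addition $M[c_{\psi_j}^{-1}]=0$ for all $j$, then $M=0$.
\end{Lem}
\begin{proof}
By \eqref{eq:bockstein}, the object $\one/(c_{\psi_1},\dots,c_{\psi_m})$ lies in the thick subcategory generated by $\bigotimes_j\cO(E/\ker\psi_j)=\cO(E/H)$. The object $M\otimes\cO(E/H)$ is the coinduction of $M|_H$, so it is zero. This proves the first claim.

For the second, $c_{\psi_m}$ acts invertibly on $M/(c_{\psi_1},\dots,c_{\psi_{m-1}})$, while inverting it gives zero. So this module vanishes, and we conclude by induction.
\end{proof}

\begin{Lem}\label{lem:rankone}
Let $C=\langle h\rangle$ have order $p$. If $h$ acts freely on $A\in\Sep(\St(C,k))$, then $A=0$.
\end{Lem}
\begin{proof}
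We work in $\stmod(kC)$, where categorical traces are ordinary traces in $k$. Call a morphism $f$ \emph{negligible} if $\operatorname{tr}(gf)=0$ for all $g$ in the opposite direction. Negligible morphisms form a tensor ideal. The endomorphism $n=h-1$ of $A$ is negligible, because it is nilpotent and commutes with every endomorphism of the module $A$.

Write $\mu$ and $\eta$ for the multiplication and unit of $A$. Then
\[
0=e(\id,h)=\mu(\id\otimes h)e_A=\eta+\mu(\id\otimes n)e_A .
\]
Hence $\eta$ is negligible, and so is $\id_A=\mu(\eta\otimes\id_A)$. Taking traces of projections, we see that every indecomposable summand of $A$ has dimension divisible by $p$. An indecomposable $kC$-module with this property is free. Thus $A=0$ in the stable category.
\end{proof}

\begin{Prop}\label{prop:support}
Let $H\le E$, and suppose that every element of $E\setminus H$ acts freely on $A\in\Sep(\St(E,S))$. Then $A[c_\chi^{-1}]=0$ for every character $\chi$ vanishing on $H$.
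\end{Prop}
\begin{proof}
Since $S$ is Noetherian, an object of its derived category vanishes if all its geometric fibers do \cite{Nee92}. We may therefore assume that $S=k$.

Let $h\in E\setminus H$. By Lemma~\ref{lem:rankone}, $A$ restricts to zero on $\langle h\rangle$. Choose the basis of characters so that $\chi_1(h)=1$ and $\chi_j(h)=0$ for $j>1$. Lemma~\ref{lem:koszul} gives $A/(c_2,\dots,c_r)=0$. The module $A[c_1^{-1}]$ is perfect over $B_1$. By Nakayama's lemma, it vanishes after localization at $(c_2/c_1,\dots,c_r/c_1)$. Therefore $h\notin V(A)$.

We have shown that all $\F_p$-rational points of $V(A)$ lie in $H$. Lemma~\ref{lem:rational} now gives $V(A)\subseteq H\otimes k$, and $c_\chi$ vanishes on this subspace.
\end{proof}

\begin{Thm}\label{thm:elabp}
The functor $\cO\colon\Cov^*(E,S)^{\op}\to\Sep(\St(E,S))$ is an equivalence.
\end{Thm}
\begin{proof}
We may assume that $\operatorname{Spec}S$ is connected. Both categories satisfy descent along finite Galois extensions $S\to S'$; for the target this is \eqref{eq:galois}.

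\emph{Full faithfulness.} After a connected Galois extension, the two schemes in question are constant. So it suffices to compute $\Map(\cO(Z),\cO(E/H))$ for a finite $E$-set $Z$ and a subgroup $H\neq1$. By adjunction, this is the set of maps $\cO(Z)|_H\to\one$ in $\St(H,S)$.

Here $\pi_0\one=S$ is nonzero and has no nontrivial idempotents. Hence such a map factors through exactly one of the factors $\cO(H/L)$ indexed by the $H$-orbits of $Z$. If $L=H$, there is a unique map $\cO(H/L)\to\one$. If $L\neq H$, choose $h\in H\setminus L$. It acts freely on $\cO(H/L)$ and trivially on $\one$. A map $f$ would satisfy $f=fh$, and so $1=e(f,fh)=f(e(\id,h))=0$, which is impossible. The set of maps is therefore $Z^H=\Hom_E(E/H,Z)$, as required.

\emph{Essential surjectivity.} Let $A\in\Sep(\St(E,S))$. The finitely many idempotents $e(\id,h)$ decompose $A$ into a product of algebras on which each $h\in E$ acts either trivially or freely. We may thus assume that $A\neq0$, that a subgroup $H$ acts trivially, and that all other elements act freely. By Proposition~\ref{prop:support},
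\begin{equation}\label{eq:torsion}
A[c_\chi^{-1}]=0\quad\text{whenever }\chi|_H=0.
\end{equation}
In particular $H\neq1$, since otherwise $A_i=0$ for all $i$.

By Proposition~\ref{prop:trivial} applied to $H$, we have $A|_H\simeq\cO(Y)$ for some $Y\in\FEt(S)$ with trivial $H$-action. By full faithfulness, the tautological action of $E$ on $A$ induces an action of $E/H$ on $Y$. This action is free, since $e(\id,h)\in\pi_0\cO(Y)=\cO(Y)$ is the idempotent of the fixed locus of $h$.

By descent and full faithfulness, it suffices to show that $A$ is in the essential image after a connected Galois extension of $S$. So we may assume that $Y$ is constant. Let $y_1,\dots,y_n$ represent its orbits. Each $y_j$ is a map $A|_H\to\one$, which is adjoint to a map $A\to\cO(E/H)$. Together they give
\[
f\colon A\longrightarrow\cO(E/H)^{\times n}.
\]

The map $f$ commutes with the tautological action. Hence $f|_H$ is induced by an $E$-map $\coprod_{j=1}^nE/H\to Y$ that sends the $j$th base point to $y_j$. This $E$-map is bijective, so the cofiber $M$ of $f$ restricts to zero on $H$. The target of $f$ also satisfies \eqref{eq:torsion}, because $c_\chi$ restricts to zero on $H$. Hence so does $M$, and Lemma~\ref{lem:koszul} gives $M=0$.
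\end{proof}

\section{The passage to general coefficients and general groups}\label{sec:general}

It remains to lift Theorem~\ref{thm:elabp} from $R/p$ to $R$ and to glue over the elementary abelian subgroups of $G$.

\begin{Conv}
Until Theorem~\ref{thm:main}, $R$ is a $p$-adically complete Noetherian ring and $S=R/p$. Reduction is then an equivalence $\FEt(R)\simeq\FEt(S)$, and we identify the two categories.
\end{Conv}

\subsection{Modular lifting}

\begin{Thm}\label{thm:elab}
For every nontrivial elementary abelian $p$-group $E$, the functor $\cO\colon\Cov^*(E,R)^{\op}\to\Sep(\St(E,R))$ is an equivalence.
\end{Thm}
\begin{proof}
By Proposition~\ref{prop:stable}(2), $R^{tE}\otimes_RS\simeq S^{tE}$. We first show that base change $\Sep(R^{tE})\to\Sep(S^{tE})$ is fully faithful.

Let $A,C\in\Sep(R^{tE})$. A power of $p$ vanishes in $\pi_0C$, so $C$ is $p$-complete. As $R$ has bounded $p$-power torsion, the tower of rings $R/p^n$ is pro-equivalent to the tower of cofibers of $p^n$ on $R$. Hence $C\simeq\lim_nC\otimes_RR/p^n$. The maps in this tower are base changes of the square-zero extensions $R/p^{n+1}\to R/p^n$. Lemma~\ref{lem:sep}(3) gives
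\[
\Map(A,C)\simeq\Map(A,C\otimes_RS)\simeq\Map(A\otimes_RS,C\otimes_RS),
\]
where the last space is formed over $S^{tE}$.

By Theorem~\ref{thm:elabp}, the composite
\[
\Cov^*(E,R)^{\op}\to\Sep(R^{tE})\to\Sep(S^{tE})
\]
is an equivalence. Since the second functor is fully faithful, both are equivalences.
\end{proof}

\subsection{Descent}

\begin{Lem}\label{lem:fixelab}
For every nontrivial elementary abelian $p$-group $E$, the functor $Z\mapsto(F\mapsto Z^F)$ is an equivalence $\Cov^*(E,S)\simeq\Fix_p(E,S)$.
\end{Lem}
\begin{proof}
A scheme $Z\in\Cov^*(E,S)$ is the union of its open and closed subschemes $Z^F$ with $F\neq1$, and $Z^F\cap Z^{F'}=Z^{FF'}$. This gives full faithfulness.

Given a fixed-point system $X$, let $Z_F\subseteq X(F)$ be the open and closed locus on which the stabilizer in $E$ is exactly $F$. The fixed-point condition gives $X(F)=\coprod_{F'\geq F}Z_{F'}$, compatibly with the structure maps. So $X$ is the system attached to $\coprod_{F\ne1}Z_F$.
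\end{proof}

For $A\in\Sep(\St(G,R))$ and $G/E\in\Orb_p(G)$, define a presheaf on $\FEt(R)$ by
\[
X_A(E)\colon\ Y\longmapsto\Map\bigl(A,\cO(G/E\times Y)\bigr).
\]
It is contravariant in $G/E$. By Theorem~\ref{thm:elab}, we can write $A|_E\simeq\cO(Z)$ with $Z\in\Cov^*(E,R)$. For $1\neq F\le E$, adjunction and the same theorem give
\begin{equation}\label{eq:points}
X_A(F)(Y)=\Hom_E(E/F\times Y,Z)=\Hom(Y,Z^F).
\end{equation}
Thus the presheaves $X_A(F)$ are representable, and $X_A$ is a fixed-point system.

\begin{Thm}\label{thm:main}
Let $G$ be a finite group. For a $p$-adically complete Noetherian ring $R$, the functor $A\mapsto X_A$ is an equivalence
\[
\Sep(\St(G,R))^{\op}\simeq\Fix_p(G,R/p).
\]
It sends $\cO(Y)$ to the system $E\mapsto Y^E$. For an arbitrary Noetherian ring $R$, these equivalences combine to
\[
\Sep(\St(G,R))^{\op}\simeq\prod_{p\,\mid\,|G|}\Fix_p(G,R/p).
\]
\end{Thm}
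\begin{proof}
The last statement follows from the first by Proposition~\ref{prop:stable}(3), so let $R$ be $p$-adically complete. If $G$ is elementary abelian, the claim follows from \eqref{eq:points}, Theorem~\ref{thm:elab}, and Lemma~\ref{lem:fixelab}.

In general, the slice of $\Orb_p(G)$ over $G/E$ is $\Orb_p(E)$. A presheaf on a category is the same as a compatible family of presheaves on its slices, and the fixed-point condition is a condition on slices. Hence
\[
\Fix_p(G,R/p)\simeq\lim_{G/E\in\Orb_p(G)^{\op}}\Fix_p(E,R/p).
\]
By Proposition~\ref{prop:stable}(1) and Lemma~\ref{lem:sep}(2), we also have
\[
\Sep(\St(G,R))\simeq\lim_{G/E\in\Orb_p(G)^{\op}}\Sep(\St(E,R)).
\]
The restriction of $X_A$ to the slice over $G/E$ is $X_{A|_E}$, by the adjunction between restriction and coinduction, and this identification is natural in $G/E$. So $A\mapsto X_A$ is a limit of equivalences. Its value on $\cO(Y)$ is given by \eqref{eq:points}, applied to the non-free part of the $E$-scheme $Y$; the free part gives the zero algebra.
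\end{proof}

\section{Permutation algebras and further consequences}\label{sec:consequences}

We now use Theorem~\ref{thm:main} to decide which tt-rings are permutation algebras. From here on the arguments are combinatorial.

\begin{Conv}
Let $R$ be a $p$-adically complete Noetherian ring. By treating components separately, we assume that $\operatorname{Spec}R/p$ is connected. We regard finite \'etale schemes as finite sets with a continuous action of its fundamental group. All constructions below are canonical, so they respect this action. We write $\cA_p(G)$ for the poset of nontrivial elementary abelian $p$-subgroups of $G$.
\end{Conv}

\subsection{Recognizing permutation algebras}

\begin{Def}
For a fixed-point system $X$, let $\Omega(X)$ be the $G$-poset of pairs $(E,x)$ with $x\in X(E)$. Here $(F,y)\le(E,x)$ if $F\le E$ and $x$ restricts to $y$. Let $\overline X$ be its finite $G$-set of connected components.
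\end{Def}

There are natural maps $X(E)\to\overline X{}^{E}$. They exhibit $X\mapsto\overline X$ as left adjoint to the functor $Y\mapsto(E\mapsto Y^E)$.

We will use the following elementary fact. If $P$ is a nontrivial $p$-group and $Z\le P$ is central of order $p$, then the inclusions $E\le EZ\geq Z$ show that $\cA_p(P)$ is connected. By Sylow's theorem, every finite group $K$ therefore acts transitively on the components of $\cA_p(K)$.

\begin{Prop}\label{prop:criterion}
Let $A\in\Sep(\St(G,R))$ and $X=X_A$. Then $A$ is a permutation algebra if and only if $X(E)\to\overline X$ is injective for every $E$. In that case $A\simeq\cO(\overline X)$.
\end{Prop}
\begin{proof}
If $X(E)=Y^E$, then $(E,y)\mapsto y$ is constant on components, which gives injectivity.

Conversely, assume injectivity. Let $\Omega_0$ be a component of $\Omega(X)$ with stabilizer $K$. If $(E,x)\in\Omega_0$, then $E$ fixes $(E,x)$, so $E\le K$. Thus $\Omega_0$ maps injectively onto a $K$-stable subset $\mathcal B\subseteq\cA_p(K)$, which is closed under passing to nontrivial subgroups.

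Suppose that $(F,y)\in\Omega_0$ and $F\le E\in\cA_p(K)$. The group $E$ preserves both $F$ and $\Omega_0$, so it fixes $y$ by injectivity. Hence $y$ extends to $X(E)$, and $E\in\mathcal B$. So $\mathcal B$ is a nonempty $K$-stable union of components of $\cA_p(K)$, and therefore equals $\cA_p(K)$.

This says that $X(E)\to\overline X{}^E$ is also surjective for every $E$. Theorem~\ref{thm:main} gives $A\simeq\cO(\overline X)$.
\end{proof}

\begin{Thm}\label{thm:sylow}
If $G$ has a normal Sylow $p$-subgroup, then
\[
\cO\colon\Cov^*(G,R)^{\op}\to\Sep(\St(G,R))
\]
is an equivalence. In particular, for a $p$-group $G$ and a separably closed field $k$ of characteristic $p$, the indecomposable tt-rings in $\stmod(kG)$ are the algebras $k^{G/H}$, one for each conjugacy class of nontrivial subgroups $H$.
\end{Thm}
\begin{proof}
Let $Y\in\Cov^*(G,R)$. Each stabilizer $G_y$ has a nontrivial normal Sylow $p$-subgroup, so $\cA_p(G_y)$ is connected. The set of components attached to the system $E\mapsto Y^E$ is therefore $Y$. Full faithfulness follows from the adjunction above and Theorem~\ref{thm:main}.

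For essential surjectivity, we check the criterion of Proposition~\ref{prop:criterion} for an arbitrary system $X$. The stabilizers in $\overline X$ automatically have order divisible by $p$. The poset $\Omega(X)$ does not change when we restrict to the normal Sylow subgroup, so we may assume that $G$ is a $p$-group.

For $1\neq P\le G$, define $X(P)$ to be the set of $P$-invariant compatible families $(x_E)_{E\in\cA_p(P)}$. This agrees with the old definition when $P$ is elementary abelian. If $Z\le P$ is central of order $p$, evaluation at $Z$ is a bijection $X(P)\to X(Z)^P$. Indeed, a point of $X(Z)^P$ extends uniquely to each $X(EZ)$, and its restrictions to the groups $E$ form the unique family with that value at $Z$. A nontrivial normal subgroup of $P$ contains such a $Z$. Hence
\begin{equation}\label{eq:normal}
X(P)\xrightarrow{\ \sim\ }X(Q)^P\qquad\text{for }1\neq Q\trianglelefteq P.
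\end{equation}

Let $\widetilde\Omega\supseteq\Omega(X)$ be the poset of all pairs $(P,x)$ with $x\in X(P)$. We claim that each $(Q,y)\in\widetilde\Omega$ lies below a unique maximal element. We argue by descending induction on $|Q|$, as in the proof of Alperin's fusion theorem.

If $(Q,y)$ is maximal, there is nothing to prove. Otherwise, let $(P_1,x_1)$ and $(P_2,x_2)$ be maximal elements above it. The groups $N_i=N_{P_i}(Q)$ strictly contain $Q$ and fix $y$. So $N=\langle N_1,N_2\rangle$ normalizes $Q$ and fixes $y$. By \eqref{eq:normal}, $y$ extends to some $w\in X(N)$, and $w|_{N_i}=x_i|_{N_i}$. Take a maximal element above $(N,w)$. By the inductive hypothesis applied to $(N_i,x_i|_{N_i})$, it equals $(P_i,x_i)$ for both $i$. This proves the claim.

Comparable elements lie below the same maximal element, so each component of $\widetilde\Omega$ has a greatest element $(P,x)$. Its only element over a subgroup $E$, if there is one, is $(E,x|_E)$. Hence $X(E)\to\overline X$ is injective.
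\end{proof}

\subsection{An example and a lifting theorem}

The hypothesis on the Sylow subgroup in Theorem~\ref{thm:sylow} cannot simply be dropped.

\begin{Exa}\label{exa:S7}
Let $G=\Sigma_7$ and $p=3$. If $E\in\cA_3(G)$ has two nontrivial orbits on $\{1,\dots,7\}$, let $X(E)$ be the set of these two orbits. Otherwise $E$ is generated by a $3$-cycle with support $U$; write $E=E_U$ and put $X(E_U)=\{U,U^c\}$. For $F\le E$, send a member of $X(E)$ to the member of $X(F)$ that contains it. These maps are bijective and $E$ acts trivially on $X(F)$, so $X$ is a fixed-point system.

For disjoint triples $U$ and $U'$, the group $E_U\times E_{U'}$ connects $(E_U,U)$ to $(E_{U'},U'^c)$, and it connects $(E_U,U^c)$ to $(E_{U'},U')$. In the sequence
\[
123,\ 456,\ 712,\ 345,\ 671,\ 234,\ 567,\ 123,
\]
consecutive triples are disjoint and the number of steps is odd. So both points of $X(E_{123})$ lie in the same component of $\Omega(X)$. By Proposition~\ref{prop:criterion}, the corresponding tt-ring in $\stmod(k\Sigma_7)$ is not a permutation algebra.
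\end{Exa}

Finally, the classification depends on the coefficients only through their reduction modulo $p$.

\begin{Cor}\label{cor:lifting}
For every finite group $G$ and every $p$-adically complete Noetherian ring $R$, base change is an equivalence
\[
\Sep(\St(G,R))\simeq\Sep(\St(G,R/p)).
\]
In particular, for a perfect field $k$ of characteristic $p$, the tt-rings in $\stmod(kG)$ and their morphisms lift uniquely to $W(k)$.
\end{Cor}
\begin{proof}
By \eqref{eq:points}, base change commutes with the two equivalences to $\Fix_p(G,R/p)$ given by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
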